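\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\concept}[1]{\textbf{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rev}{rev}
\DeclareMathOperator{\cyc}{cyc}

\begin{document}

\title{Logarithmic Lower Bounds for Quantum Dynamic Data Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study dynamic data structures whose memory consists of qubits and whose operations may read and write cells in superposition. Classical cell-probe lower bounds can fail in this model, and to our knowledge no super-constant lower bound was known for any problem whose operations take and return a constant number of words.
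We prove that partial sums, dynamic trees and online convolution require $\Omega(\log n)$ amortized probes to cells of $\Theta(\log n)$ qubits, even with bounded error. This matches the classical upper bounds and determines the quantum cell-probe complexity of all three problems. We also prove worst-case $\Omega(\log n)$ bounds for two decision problems: connectivity without error, and directed reachability with bounded error.
The proofs build on the idea of Wang and Yin~\cite{wy14} of naming all cells touched by a batch of operations at once. We turn it into an exact identity with signed coefficients, which respects interference and costs a constant number of bits per probe.
\end{abstract}

\section{Introduction}

A dynamic data structure keeps a database in a memory of $w$-bit cells and serves updates and queries as they arrive. The cell-probe model~\cite{yao} charges an operation only for the cells it reads or writes. In this introduction $w=\Theta(\log n)$, and every operation takes and returns $O(1)$ words.

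The main dynamic lower bounds in this model come from three arguments:
\begin{itemize}
\item The chronogram: Fredman and Saks~\cite{fs89} divide the updates into epochs and show that a query reads a cell from most of them. This gives bounds of $\Omega(\log n/\log\log n)$.
\item Information transfer: P\v{a}tra\c{s}cu and Demaine~\cite{pd06} count the cells written in one interval of time and read in the next, and sum over all lengths of intervals. This gives the tight $\Omega(\log n)$ bounds for partial sums and for connectivity in forests.
\item The chronogram with cell sampling: Larsen~\cite{lar12a} shows that a query reads many cells from each epoch. This gives bounds of $\Omega((\log n/\log\log n)^2)$. The method has since been developed for decision problems~\cite{lwy18,ly23,ko26}.
\end{itemize}
Each argument asks, for every probe, which operation was the last to write the probed cell.

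For \emph{quantum} data structures this question has no answer. The cells hold qubits, and a probe swaps a register with a cell whose address is in superposition. This is the random-access gate with which quantum algorithms maintain their data~\cite{amb07,aclwz20,blps22}. One probe may have nonzero amplitude on every cell, and recording where it went changes the rest of the computation.

Some classical bounds are in fact false in this model. Deciding whether a node has a marked ancestor, in a tree of depth $O(\log n)$ with changing marks, classically takes $\Omega(\log n/\log\log n)$ time per operation~\cite{ahr98}. Grover search~\cite{gro96} over the ancestors takes $O(\sqrt{\log n})$ probes, with constant update time. It is therefore natural to ask \emph{whether quantum memory can also beat the logarithmic cost of partial sums and dynamic trees}. As far as we know, even constant time had not been excluded. We show that it cannot.

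A quantum run is a sum over sequences of addresses. With $s$ cells, bounding the terms one at a time costs $\Theta(\log s)$ bits per probe in the exponent. An answer is worth only $O(\log n)$ bits, so this approach stops at constant time. We need to pay $O(1)$ bits per probe. Wang and Yin~\cite{wy14} achieve that rate for certificates in classical static data structures. They forget the order of the probes and name the $kt$ cells used by $k$ queries all at once. This takes $\log\binom{s}{kt}$ bits, which is $O(kt)$ when $kt=\Omega(s)$.

Two things have to be added to their idea. First, amplitudes cancel, so every term must be counted exactly once, and we arrange this with negative coefficients. Second, a dynamic bound involves batches of all lengths, most of them much shorter than $s$, and the useful length differs from term to term.

\subsection{Our contributions}
\begin{enumerate}
\item We introduce \emph{signed covers}, which express a quantum run as a linear combination of runs confined to prescribed sets of cells. A covering lemma for one operation has essentially the parameters of~\cite{wy14}. It extends the static lower bound of Larsen~\cite{lar12b} for polynomial evaluation to quantum tables.
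\item We prove a multi-level covering lemma for sequences of operations. It gives a direct-product theorem for quantum data structures (Theorem~\ref{thm:product}), and from it tight bounds for partial sums, dynamic trees and online convolution (Theorem~\ref{thm:main}). This is our main result.
\item We obtain lower bounds for connectivity and reachability. The reductions run the data structure in superposition to extract $\Omega(\log n)$ bits per Boolean query. They succeed with exponentially small probability, which suffices for the direct-product theorem.
\end{enumerate}
Table~\ref{tab:results} lists the results. We do not obtain trade-offs for large update time, or logarithmic bounds for partial sums of single bits or for connectivity with bounded error.

\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|}
\hline
problem & quantum lower bound proved here & classical complexity\\
\hline
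partial sums of words & $\Omega(\log n)^\star$ & $\Theta(\log n)$~\cite{pd06}\\
\hline
dynamic trees & $\Omega(\log n)^\star$ & $\Theta(\log n)$~\cite{pd06,st83}\\
\hline
online convolution & $\Omega(\log n)^\star$ & $\Theta(\log n)$~\cite{cj11}\\
\hline
connectivity in forests & $\Omega(\log n)^\dagger$ & $\Theta(\log n)$~\cite{pd06,st83}\\
\hline
directed reachability & $\Omega(\log n)^\diamond$ & $\omega(\log n)$~\cite{ly23}\\
\hline
static polynomial evaluation & $\Omega\left(\log n/\log(2+\frac sn)\right)^\diamond$ & same lower bound~\cite{lar12b}\\
\hline
\end{tabular}

\smallskip
\begin{tabular}{rl}
$\star$: & bounded error, expected amortized time;\\
$\diamond$: & bounded error, worst-case time;\\
$\dagger$: & no error, worst-case time.
\end{tabular}
\caption{Lower bounds for cells of $\Theta(\log n)$ qubits. In the last row the field has size $\Theta(n^2)$.}\label{tab:results}
\end{table}

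\subsection{Related work}
Quantum probes to a static classical table were studied in~\cite{rsv02} for membership and by Sen and Venkatesh~\cite{sv01} for predecessor search. The predecessor bound is for \emph{address-only} algorithms. Viewed as a message, an unrestricted probe is long enough to carry the whole query, so the direct reduction to communication complexity gives nothing. We make no such restriction, but we do not treat predecessor search.

The tree of time intervals, the bit-reversal sequence, the grid of permutations and the use of separators all come from~\cite{pd06}. Classical dynamic bounds for exponentially small success probability appear in~\cite{wy16}. Batching queries to save address bits goes back to~\cite{pt09}, and our random sets of cells are a form of cell sampling~\cite{ptw10,lar12b}.

On the quantum side, Proposition~\ref{prop:cover} is a version of the polynomial method~\cite{bbcmw01}. Polynomial arguments for direct-product theorems, and the replacement of a short quantum state by noise, are used in~\cite{aar05,ksw07}. Signed combinations of smaller circuits are familiar from circuit cutting~\cite{phow20}. Running a Boolean computation forward and backward to extract many bits is the method of Cleve \textit{et al.}~\cite{cdnt98}, based on~\cite{bv97}. The main new ingredient here is Lemma~\ref{lem:multi}.

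\section{Signed covers in quantum data structures}

Logarithms are binary, $[s]=\{1,\dots,s\}$, and for a statement $S$ we write $[S]$ for its truth value.

The \concept{memory} has $s\le 2^w$ cells of $w$ qubits each. An operation receives a classical input and a fresh workspace of any finite size. The workspace includes an address register with basis $[s]$ and a data register of $w$ qubits. A \concept{probe} is the unitary
\[
R=\sum_{c\in[s]}\Pi_c\otimes \mathrm{SWAP}(\text{data register},\text{cell }c),
\]
where $\Pi_c$ projects the address register onto $\ket c$. Between probes, the operation applies unitaries and measurements to its workspace for free, and the outcomes may decide whether it probes again. Finally it gives a classical output, and its workspace is discarded. Public random coins are allowed.

Two probes can fetch the addressed cell and put it back, with arbitrary work on its content in between. The model therefore includes classical reads and writes, the usual quantum query, and probes controlled by a qubit. Queries may change the memory. In a dynamic problem, the initial memory is any state independent of the inputs. A data structure has \concept{bounded error} if, in every sequence of operations, each query is answered correctly with probability at least $2/3$. The errors may be correlated.

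A \concept{process} is a sequence of $T$ such procedures, called \concept{steps} and numbered $0,\dots,T-1$. One step may bundle several operations.

A \concept{plan} is a tuple $P=(P_0,\dots,P_{T-1})$ of subsets of $[s]$. Its size is $|P|=\sum_\tau|P_\tau|$. Inclusion and intersection of plans are taken coordinatewise. To run a process \concept{under $P$}, we precede each probe of step $\tau$ by the two-outcome measurement that asks whether the address lies in $P_\tau$. If it does not, the step \concept{aborts} with no output, and the next step begins. Under $P$, step $\tau$ thus acts on no cell outside $P_\tau$. We write $\Pr_P$ for probabilities in this run and $\Pr$ for those in the original run.

A plan plays the part of a certificate: it lists cells that suffice for a run. A classical argument needs only that every run is contained in some plan from a small family. We need an identity.

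\begin{definition}
An \concept{expression} $\phi$ assigns a real coefficient $\gamma_P$ to each plan $P$. Its value at a plan $Q$ is $\phi(Q)=\sum_P\gamma_P\,[Q\subseteq P]$. Its \concept{weight} is $\sum_P|\gamma_P|$, and it \concept{uses} the plans with $\gamma_P\ne0$. It is a \concept{signed cover of order $N$} if $\phi(Q)=1$ whenever $|Q|\le N$.
\end{definition}

A random plan $P$ defines an expression of weight $1$, whose value at $Q$ is the probability that $Q\subseteq P$. The full plan gives the constant $1$. We multiply expressions by the rule $[Q\subseteq P][Q\subseteq P']=[Q\subseteq P\cap P']$. Values then multiply, and the weight of a product is at most the product of the weights.

\begin{proposition}\label{prop:cover}
Let $\mathcal E$ be an event, determined by the inputs, coins and measurement outcomes of a process, which implies that no step aborts and that at most $N$ probes are made in total. For every signed cover $(\gamma_P)$ of order $2N$,
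\[
\Pr[\mathcal E]=\sum_P\gamma_P\Pr\nolimits_P[\mathcal E].
\]
\end{proposition}
\begin{proof}
By linearity we may fix the inputs, the coins and a pure initial state $\psi$. We may also fix one complete sequence of outcomes of the process's own measurements that satisfies $\mathcal E$. This sequence determines the number $p\le N$ of probes, the step $\tau_j$ that makes the $j$-th probe, and the linear operators $E_0,\dots,E_p$ applied between probes. For $c\in[s]^p$, let
\[
\psi_c=E_pR\,\Pi_{c_p}\cdots E_1R\,\Pi_{c_1}E_0\,\psi .
\]
Under $P$, the probability of seeing these outcomes with no abort is
\[
\Bigl\|\sum_{c:\ c_j\in P_{\tau_j}\text{ for all }j}\psi_c\Bigr\|^2
=\sum_{c,c'}\langle\psi_{c'},\psi_c\rangle\,[Q^{c,c'}\subseteq P],
\]
where $Q^{c,c'}_\tau=\{c_j,c'_j:\tau_j=\tau\}$. Each $Q^{c,c'}$ has size at most $2N$. Multiplying by $\gamma_P$ and summing over $P$ therefore gives $\|\sum_c\psi_c\|^2$, the probability of the same outcomes in the original run.
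\end{proof}

\section{The covering lemma}

In this section $T=1$, so a plan is a set of cells. The direct-sum argument of~\cite{wy14} merges $k$ certificates of size $N$ into one set of $kN$ cells. It loses a factor $\binom{s}{kN}$, which is at most $(es/kN)^N$ per certificate. Counting exactly costs only a further factor $2^N$.

\begin{lemma}[covering lemma]\label{lem:single}
Let $k,N\ge1$ be integers with $kN\le s$. There is a signed cover of order $N$ and weight at most $\left(\frac{2es}{kN}\right)^N$ that uses only sets of at most $kN$ cells.
\end{lemma}
\begin{proof}
Let $|Q|\le N$. A uniformly random set of $u$ cells contains $Q$ with probability $f_Q(u)=\prod_{0\le j<|Q|}\frac{u-j}{s-j}$. This is a polynomial in $u$ of degree at most $N$, and $f_Q(s)=1$. Lagrange interpolation at $0,k,\dots,Nk$ gives
\[
1=\sum_{i=0}^N f_Q(ik)\prod_{0\le j\le N,\ j\ne i}\frac{s-jk}{(i-j)k}.
\]
Each $f_Q(ik)$ is the value at $Q$ of an expression of weight $1$. The total weight is at most $(s/k)^N\sum_i\frac1{i!(N-i)!}=(2s/k)^N/N!\le(2es/kN)^N$.
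\end{proof}

\subsection{Application}
In \concept{polynomial evaluation}, the database is a polynomial $y$ of degree less than $n$ over $\F_q$, and a query $x\in\F_q$ asks for $y(x)$. The table may be any state that depends on $y$. It has to serve only one query, which may destroy it.

\begin{theorem}\label{thm:static}
Fix $\epsilon>0$, and let $2\le n\le q^{1-\epsilon}$ with $q$ sufficiently large. If polynomial evaluation can be solved with $s$ cells, at most $t$ probes and bounded error, then
\[
t=\Omega\left(\min\left\{\frac{n\log q}{w},\ \frac{\log q}{\log\bigl(2+\frac{sw}{n\log q}\bigr)}\right\}\right).
\]
\end{theorem}
\begin{proof}
Take $x$ and $y$ uniformly at random, and fix the coins so that the success probability is at least $2/3$. Let $r\in\{n-1,n\}$ be even and let $u=\epsilon r\log q/(4w)$.

Under a set $P$ of at most $u$ cells, query $x$ is a POVM $(G_{x,a})_{a\in\F_q}$ on a space of dimension $\Delta\le 2^{uw}$, where we count an abort as the answer $0$. Its success probability is at most $1/q+\E_y\|Z\|$, where
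\[
Z=\frac1q\sum_{x}\left(G_{x,y(x)}-I/q\right).
\]
The matrices in the sum are Hermitian and $r$-wise independent, with mean zero and norm at most $1$. Hence only $r$-tuples with at most $r/2$ distinct points contribute to $\E\tr Z^r$, and
\[
\E\|Z\|^r\le\E\tr Z^r\le\Delta\, q^{-r}\binom q{r/2}(r/2)^r\le\Delta\,(2n/q)^{r/2}.
\]
Since $\Delta^{1/r}\le q^{\epsilon/4}$, the success probability under $P$ is at most $3q^{-\epsilon/4}$. In particular $s>u$ and $t\ge1$.

If $2t>u$ we are done. Otherwise apply Lemma~\ref{lem:single} with $N=2t$ and $k=\lfloor u/N\rfloor$, so that $u/2\le kN\le u$. Proposition~\ref{prop:cover} gives $2/3\le(4es/u)^{2t}\cdot3q^{-\epsilon/4}$, which is the second bound.
\end{proof}

\section{Multi-level covering lemma}

From here on $T=2^L$ with $L\ge1$. For $0\le\ell\le L$, divide the steps into consecutive intervals of length $2^\ell$, the \concept{blocks of level $\ell$}. A block of level $\ell\ge1$ has a left half $A$ and a right half $B$, and we write it as $(A,B)$. For a plan $P$ and a set $A$ of steps, let $P(A)=\bigcup_{\tau\in A}P_\tau$. The \concept{overlap} of $P$ at level $\ell$ is the sum of $|P(A)\cap P(B)|$ over the blocks $(A,B)$ of that level.

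\begin{lemma}[multi-level covering lemma]\label{lem:multi}
Let $N\ge0$ be an integer, and let $\Lambda\subseteq[L]$ be a set of $K$ levels, where $K$ is a power of two. There is a signed cover of order $N$ and weight at most $2^{23N}(Ts)^{N/K}$ such that every plan it uses has overlap at most $N/K$ at some level in $\Lambda$.
\end{lemma}

\paragraph{Remark 1.}
For $K=\Omega(L)$ and $s=T^{O(1)}$, the weight is $2^{O(N)}$. This is the rate of $O(1)$ bits per probe that the count $\binom sN$ gives when $N=\Omega(s)$. Here it holds although most blocks touch a tiny part of the memory.

\paragraph{Remark 2.}
Every plan of size at most $N$ has overlap at most $N/K$ at some level in $\Lambda$. Classically one fixes a level that is good on average. Terms that cancel cannot be averaged in this way, so the level has to be chosen separately for each term. We choose it by a binary search whose questions become geometrically cheaper.

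\medskip
The proof has two parts: (1) finding a level of small overlap, and (2) separating the two halves of each block at that level. Define
\[
D_\ell(Q)=\sum_{\text{blocks $X$ of level }\ell}|Q(X)|.
\]
The overlap of $Q$ at level $\ell$ is $D_{\ell-1}(Q)-D_\ell(Q)$. In particular $|Q|=D_0(Q)\ge\dots\ge D_L(Q)\ge0$. The next lemma gives the price of asking for one of these numbers.

\begin{lemma}\label{lem:ask}
Let $N\ge1$, $j\ge0$ and $0\le\ell\le L$. Let $V=\{b,\dots,b+d\}\subseteq\{0,\dots,N\}$ with $d\le N/2^j$. There are expressions $(\phi_v)_{v\in V}$, of total weight at most $2^{(5+j)N/2^j}$, such that $\phi_v(Q)=[D_\ell(Q)=v]$ whenever $D_\ell(Q)\in V$.
\end{lemma}
\begin{proof}
If $d=0$, take the constant $1$. Otherwise, choose independently for each block of level $\ell$ a set that contains each cell independently with probability $e^{-1/N}$. Give this set to every step of the block. This random plan is an expression $z$ of weight $1$ with $z(Q)=e^{-D_\ell(Q)/N}$. The expressions
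\[
\phi_v=\prod_{u\in V\setminus\{v\}}\frac{z-e^{-u/N}}{e^{-v/N}-e^{-u/N}}
\]
have the required values. Each numerator has weight at most $2$, and each denominator has absolute value at least $|u-v|/(eN)$. The total weight is thus at most
\[
\sum_{i=0}^d\frac{(2eN)^d}{i!\,(d-i)!}=\frac{(4eN)^d}{d!}\le\left(\frac{32N}{d}\right)^d .
\]
The last quantity increases with $d$ on $(0,N]$, and equals $2^{(5+j)N/2^j}$ at $d=N/2^j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:multi}]
For $N=0$, take the empty plan. Now let $N\ge1$, and let $Q$ range over the plans of size at most $N$.

\emph{Finding a level.} We describe a decision tree that examines $Q$. It maintains a set of candidate levels, and an interval $[b,a]$ that contains $D_{\ell-1}(Q)$ and $D_\ell(Q)$ for every candidate $\ell$. Initially these are $\Lambda$ and $[0,N]$.

In round $j=0,\dots,\log K-1$, the tree splits the candidates into a lower and an upper half. It asks for $v=D_\lambda(Q)$, where $\lambda$ is the largest level in the lower half. By monotonicity, $[v,a]$ is a valid interval for the lower half and $[b,v]$ is valid for the upper half. The tree keeps the half with the shorter interval, say the lower half in a tie. So $a-b\le N/2^j$ at the start of round $j$. When one level $\ell$ remains, the tree asks for $D_{\ell-1}(Q)$ and $D_\ell(Q)$. Each leaf $\omega$ therefore specifies a level $\ell$, the value $D=D_\ell(Q)$, and the overlap $k\le N/K$ of $Q$ at that level.

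Apply Lemma~\ref{lem:ask} at every node, with the interval known there. Let $\chi_\omega$ be the product of the expressions $\phi_v$ along the path to $\omega$. If $Q$ reaches $\omega$, every factor is $1$. Otherwise, the factor at the first node where $Q$ leaves the path is $0$. Hence $\chi_\omega(Q)=[Q\text{ reaches }\omega]$. The last two questions cost at most $2^{5N}$ each, so the total weight of all the $\chi_\omega$ is at most
\[
2^{10N}\prod_{j\ge0}2^{(5+j)N/2^j}=2^{22N}.
\]

\emph{Separating the halves.} Fix a leaf $\omega$, with values $\ell,D,k$. Consider the pairs $(X,c)$ of a block $X$ of level $\ell$ and a cell $c$. For each set $C$ of exactly $k$ pairs, define a random plan $P^C$ as follows. If $(X,c)\in C$, give $c$ to every step of $X$. Otherwise toss an independent fair coin to select a half of $X$, and give $c$ to the steps of that half. Every outcome has overlap $k$ at level $\ell$.

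Suppose $Q$ reaches $\omega$. Exactly $D$ pairs $(X,c)$ have $c\in Q(X)$. Exactly $k$ of them are shared, meaning that $c$ occurs in both halves of $X$. If $C$ is the set of shared pairs, then $Q\subseteq P^C$ with probability $2^{-(D-k)}$. Any other $C$ misses a shared pair, and then the probability is $0$. So the expression
\[
\eta_\omega(Q)=2^{D-k}\sum_C\Pr[Q\subseteq P^C]
\]
equals $1$ at every $Q$ that reaches $\omega$. Its weight is at most $2^N(Ts)^k$.

It follows that $\sum_\omega\chi_\omega\eta_\omega$ is a signed cover of order $N$ with the stated weight. Each plan it uses is contained in an outcome of some $P^C$, and shrinking a plan cannot increase its overlap.
\end{proof}

\subsection{A direct-product theorem}

An \concept{online problem} gives step $\tau$ a random input $x_\tau$ and asks it for $m$ answers. The inputs are independent, and the correct answers of step $\tau$ are functions of $x_0,\dots,x_\tau$. We call the $M=Tm$ places for answers \concept{slots}.

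\begin{definition}
An online problem is \concept{$h$-fresh} if the following holds for every block $(A,B)$, every fixing of the inputs outside $A$, and every set $J$ of slots of $B$: the tuple of correct answers in $J$ takes each value with probability at most $2^{-h|J|}$.
\end{definition}

\begin{theorem}\label{thm:product}
Consider any process for an $h$-fresh problem, any set $J$ of at least $mT^{11/12}$ slots, and any integer $N\ge0$. The probability that the process makes at most $N$ probes and answers all of $J$ correctly is at most
\[
2^{(54+24w/L)N-h|J|/4}.
\]
\end{theorem}

We first bound the success probability under a plan of small overlap.

\begin{lemma}\label{lem:thin}
Consider a process for an $h$-fresh problem in which every step always halts. Let $P$ have overlap $k$ at level $\ell$, and let $J$ be a set of slots in the right halves of blocks of level $\ell$. Under $P$, all of $J$ is answered correctly with probability at most $2^{2kw-h|J|}$.
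\end{lemma}
\begin{proof}
Fix the public coins. Modify the run as follows: between the halves of each block $(A,B)$ of level $\ell$, apply an independent uniformly random Pauli operator to every qubit of the cells in $P(A)\cap P(B)$. With probability $4^{-kw}$, all of these operators are the identity. So it suffices to bound the success probability of the modified run by $2^{-h|J|}$.

Take one block $(A,B)$, and condition on the inputs and outputs of all earlier steps. This determines a state $\rho$ of the memory and leaves the distribution of the inputs $x_A,x_B$ unchanged. With their outputs ignored, the steps of $A$ form a trace-preserving map on the cells $P(A)$. They do not change the reduced state of the other cells. The random Pauli operators then replace the cells $P(A)\cap P(B)$ by a maximally mixed state, in tensor product with everything else.

When $B$ begins, the state of the cells $P(B)$ is therefore the tensor product of a maximally mixed state and the restriction of $\rho$ to $P(B)\setminus P(A)$. This state does not depend on $x_A$, and the steps of $B$ act on no other cells. Given $x_B$, their outputs are thus independent of $x_A$. By freshness, if $B$ contains $j$ slots of $J$, they are all correct with conditional probability at most $2^{-hj}$. Multiplying over the blocks proves the lemma.
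\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
We may let each step abort instead of making an $(N+1)$-st probe, since this does not affect the event in question.

Call a level \emph{good} if at least a quarter of $J$ lies in the right halves of its blocks. The step $\tau$ containing a uniformly random slot of $J$ has entropy at least $\log(|J|/m)\ge11L/12$. The $L$ bits of $\tau$ indicate its half at each level. At a level that is not good, the bit is $1$ with probability below $1/4$, so its entropy is below $5/6$. By subadditivity of entropy, at least $L/2$ levels are good. Choose a set $\Lambda$ of $K\ge L/4$ good levels, with $K$ a power of two.

Lemma~\ref{lem:multi} gives a signed cover of order $2N$ and weight at most
\[
2^{46N}(Ts)^{8N/L}\le2^{54N+8Nw/L}.
\]
Every plan it uses has overlap at most $8N/L$ at a good level. Apply Lemma~\ref{lem:thin} to the slots of $J$ in the right halves at that level. It shows that the event has probability at most $2^{16Nw/L-h|J|/4}$ under the plan. Proposition~\ref{prop:cover} completes the proof.
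\end{proof}

\begin{corollary}\label{cor:amortized}
Let $h\ge16$ and $L\ge12$. If a process for an $h$-fresh problem answers each slot correctly with probability at least $2/3$, then its expected number of probes is $\Omega\bigl(hM/(1+w/L)\bigr)$.
\end{corollary}
\begin{proof}
Let $\mu$ be this expectation and let $N=\lfloor6\mu\rfloor$. By Markov's inequality, more than half of the answers are wrong with probability at most $2/3$, and more than $N$ probes are made with probability at most $1/6$. Since $M/2\ge mT^{11/12}$, a union bound over the sets of at least $M/2$ slots gives
\[
1/6\le2^M\cdot2^{(54+24w/L)N-hM/8}.
\]
Hence $(54+24w/L)N\ge hM/16-3$.
\end{proof}

\subsection{Applications}\label{sec:apps}

We consider three problems.
\begin{itemize}
\item In \concept{partial sums}, the database is an array of $n$ integers modulo $2^\delta$, initially zero. An update adds a value to an entry, and a query asks for the sum of a prefix.
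\item In \concept{dynamic trees}, the database is a rooted forest on $n$ vertices, initially without edges. An update cuts a vertex from its parent, or links a root below a vertex of another tree. A query asks for the root of a vertex.
\item In \concept{online convolution}, a vector $\kappa\in\F_p^n$ is fixed, where $p>n$ is prime. Elements $x_0,\dots,x_{n-1}$ arrive one at a time, and $\sum_{i\le\tau}\kappa_{\tau-i}x_i$ must be reported when $x_\tau$ arrives.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $w\ge\log n$. For every bounded-error quantum data structure, some sequence of $O(n)$ operations takes an expected number of probes that is
\begin{enumerate}
\item $\Omega\left(\frac{\delta}{w}\,n\log n\right)$ for partial sums with $\delta\ge16$;
\item $\Omega\left(\frac{\log n}{w}\,n\log n\right)$ for dynamic trees;
\item $\Omega\left(\frac{\log p}{w}\,n\log n\right)$ for online convolution with $\kappa_0=0$ and $\kappa_j=1/j$ for $j\ge1$.
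\end{enumerate}
In particular, each problem needs $\Omega(\log n)$ amortized probes when $w$, $\delta$ and $\log p$ are $\Theta(\log n)$.
\end{theorem}

The first two parts use the \concept{bit-reversal problem} over a finite group $G$, following~\cite{pd06}. An array $g_0,\dots,g_{T-1}$ initially holds the identity everywhere. Let $\rev(\tau)$ be the number obtained by reversing the $L$ bits of $\tau$. Step $\tau$ sets $g_{\rev(\tau)}$ to a uniformly random $x_\tau\in G$ and asks for $g_0g_1\cdots g_{\rev(\tau)}$.

\begin{proposition}\label{prop:reversal}
For every block $(A,B)$ and every fixing of the inputs outside $A$, the products asked for in $B$ are independent and uniform in $G$.
\end{proposition}
\begin{proof}
The steps of the block agree on their high bits, and the next bit distinguishes $A$ from $B$. After reversal, their positions therefore alternate as $a_1<b_1<a_2<b_2<\cdots$, with $a_j\in\rev(A)$ and $b_j\in\rev(B)$. The product asked for at $b_j$ consists of $g_{a_1},\dots,g_{a_j}$, each occurring once, and fixed elements. Given $g_{a_1},\dots,g_{a_{j-1}}$, it is uniform, while the products at $b_1,\dots,b_{j-1}$ are determined.
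\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In each case we give a fresh problem with $M=\Theta(n)$ and $L=\Theta(\log n)$, and apply Corollary~\ref{cor:amortized}.

For partial sums, take $L=\lfloor\log n\rfloor$, $m=1$ and $G=\mathbb Z/2^\delta\mathbb Z$. A step is one update and one query. By Proposition~\ref{prop:reversal}, the problem is $\delta$-fresh.

For dynamic trees, take $L=\lfloor\frac12\log n\rfloor-1$ and $m=T$, and let $G$ be the symmetric group on $[m]$. The vertices $(i,a)$, with $0\le i\le T$ and $a\in[m]$, form $T+1$ columns. The parent of $(i+1,a)$ is $(i,g_i(a))$, so its root is $(0,g_0\cdots g_i(a))$. The $M$ links that build the starting forest determine the initial state of the process. Step $\tau$ changes $g_{\rev(\tau)}$ by $m$ cuts and $m$ links. Its $m$ slots ask for the roots of the vertices in column $\rev(\tau)+1$. A uniform permutation takes prescribed values at $j$ given points with probability at most $(m-j)!/m!\le(m!)^{-j/m}\le(e/m)^j$. By Proposition~\ref{prop:reversal}, the problem is $\log(m/e)$-fresh.

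For online convolution, take $L=\lfloor\log n\rfloor$, $m=1$ and uniform inputs. With the inputs outside $A$ fixed, the answers of $B$ are an affine function of $x_A$ with matrix $(1/(b-a))_{b\in B,a\in A}$. This is a Cauchy matrix, so it is invertible, and the problem is $(\log p)$-fresh.
\end{proof}

\section{Lower bounds implied by dynamic trees}

A Boolean answer is never more than $1$-fresh, so decision problems need a reduction. We reduce from the online problem just constructed for dynamic trees, which we call the \concept{grid problem}. The reductions may lose a constant factor in success probability for every slot.

\begin{lemma}\label{lem:grid}
Let $w\ge\log n$, with $n$ sufficiently large. Suppose that a process for the grid problem always makes $O(Mt)$ probes, and answers a fixed set of at least $M/200$ slots correctly with probability at least $2^{-4M}$. Then $t=\Omega(\log^2n/w)$.
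\end{lemma}
\begin{proof}
Theorem~\ref{thm:product} gives $-4M\le O(Mt\,w/\log n)-\frac{M}{800}\log(m/e)$, and $m=\Theta(\sqrt n)$.
\end{proof}

We use the following standard fact. By deferring measurements and using controlled probes, a procedure that makes at most $t$ probes can be written as a unitary circuit with $2t$ probes, controlled by a register that holds its input. The inverse circuit also makes $2t$ probes.

\subsection{Connectivity}

In \concept{dynamic connectivity}, edges of an undirected graph on $n$ vertices are inserted and deleted, and a query asks whether two vertices are connected.

\begin{theorem}\label{thm:conn}
Let $w\ge\log n$. If a quantum data structure for dynamic connectivity never errs and makes at most $t$ probes per operation, then $t=\Omega(\log^2n/w)$. This holds even if the graph is always a forest.
\end{theorem}

Connectivity queries can count the cycles in a union of two matchings. We show that this count, computed once in superposition, can reveal a whole matching. Raz and Spieker~\cite{rs95} analyzed a related matrix by representation theory. Write $\cyc(\pi)$ for the number of cycles of a permutation $\pi$, including fixed points.

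\begin{proposition}[Jucys~\cite{juc74}]\label{prop:jucys}
For $z\in\mathbb C$, the central element $\sum_{\pi\in S_m}z^{\cyc(\pi)}\pi$ acts on the irreducible representation with Young diagram $\lambda$ as the scalar $\prod_{(r,c)\in\lambda}(z+c-r)$, where $(r,c)$ is the box in row $r$ and column $c$.
\end{proposition}

\begin{lemma}\label{lem:cycles}
Let $F$ be the matrix with entries $F_{\sigma,\pi}=\ii^{\cyc(\sigma\pi^{-1})}/\sqrt{m!}$, for $\sigma,\pi\in S_m$ and $\ii=\sqrt{-1}$. Then $F$ is invertible and $\|F^{-1}\|\le4^m$.
\end{lemma}
\begin{proof}
The regular representation is an orthogonal sum of irreducible ones. By Proposition~\ref{prop:jucys}, the singular values of $\sqrt{m!}\,F$ are therefore the numbers $\prod_{(r,c)\in\lambda}|\ii+c-r|$. A diagonal of $\lambda$ with $k$ boxes forces a $k\times k$ square, so $k\le\sqrt m$. Order the boxes by increasing $|c-r|$. If the $j$-th box has $|c-r|=d$, then
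\[
j\le(2d+1)\sqrt m\le\sqrt{5m}\,\sqrt{1+d^2}=\sqrt{5m}\,|\ii+c-r|.
\]
The product is thus at least $m!/(5m)^{m/2}\ge\sqrt{m!}\,(5e)^{-m/2}\ge\sqrt{m!}\,4^{-m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conn}]
Maintain the forest of the grid problem as an undirected graph. Consider a step that has made its updates and must report the roots of column $i$. Let $(0,\pi(a))$ be the root of $(i,a)$.

For $\sigma\in S_m$, define the following test. For $a=1,\dots,m$, ask whether $(i,a)$ and $(0,\sigma(a))$ are connected, and insert an edge between them if they are not. The graph remains a forest. Once each of the original $m$ paths is contracted to its root, the tested pairs are $\{\pi(a),\sigma(a)\}$, and they form the cycles of $\sigma\pi^{-1}$. Exactly the last pair tested in each cycle is found connected. So the test counts $\cyc(\sigma\pi^{-1})$ positive answers, with certainty.

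Prepare the uniform superposition over $\sigma$. Run the test as a unitary circuit, multiply the state by $\ii$ to the power of the count, and run the circuit backward. For each $\sigma$ the count has a definite value, so the memory and the workspaces are restored exactly. The register for $\sigma$ is left in the state $F\ket\pi$, unentangled with them.

By Lemma~\ref{lem:cycles}, the operator $4^{-m}F^{-1}$ has norm at most $1$. It is therefore the operator of one outcome of some measurement on this register. That outcome has probability $16^{-m}$ and leaves the state $\ket\pi$, which gives all $m$ answers. The memory is unaffected whatever the outcome. Doing this in every step takes $O(Mt)$ probes and answers all slots correctly with probability at least $16^{-M}$. Lemma~\ref{lem:grid} applies.
\end{proof}

\subsection{Reachability}

In \concept{dynamic reachability}, edges of a directed graph on $n$ vertices are inserted and deleted, and a query asks whether there is a path from one given vertex to another.

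\begin{theorem}\label{thm:reach}
Let $w\ge\log n$. If a bounded-error quantum data structure for dynamic reachability makes at most $t$ probes per operation, then $t=\Omega(\log^2n/w)$. This holds even for acyclic graphs with $O(n)$ edges.
\end{theorem}

With errors, running a query backward no longer restores the memory, and later queries lose their guarantee. The next lemma shows that a constant fraction of them can still succeed together. Its proof uses the usual device for Bernstein-type inequalities with a Gaussian weight. We need Bernstein's inequality (see~\cite{be95}): a real polynomial $g$ of degree at most $D$ satisfies $|g'(0)|\le(D/y_0)\max_{|y|\le y_0}|g(y)|$.

\begin{lemma}\label{lem:ordered}
Let $M\ge200$, let $H_1,\dots,H_M$ be Hermitian operators of norm at most $1$, and let $\psi$ be a unit vector with $\langle\psi,H_j\psi\rangle\ge1/3$ for all $j$. For $J\subseteq[M]$, let $H_J$ be the product of the $H_j$ with $j\in J$, with larger indices on the left. Then $\|H_J\psi\|\ge2^{-M}$ for some $J$ with $|J|>M/200$.
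\end{lemma}
\begin{proof}
For real $y$, let
\[
f(y)=\bigl\langle\psi,(I+\ii yH_M)\cdots(I+\ii yH_1)\psi\bigr\rangle=\sum_J(\ii y)^{|J|}\langle\psi,H_J\psi\rangle .
\]
Each factor has norm at most $\sqrt{1+y^2}$, so $|f(y)|\le e^{My^2/2}$. Let $d=\lfloor M/200\rfloor$, and let $f_d$ consist of the terms of degree at most $d$. If the lemma fails, then $|f_d(y)|\le e^{My^2/2}+1$ for $|y|\le1$. The real polynomial
\[
g(y)=\left(1-\frac{My^2}{2d}\right)^d\operatorname{Im}f_d(y)
\]
has degree at most $3d$. For $|y|\le\sqrt{2d/M}$, its first factor lies between $0$ and $e^{-My^2/2}$, so $|g(y)|\le2$. Bernstein's inequality gives $|g'(0)|\le3\sqrt{2dM}\le3M/10$. But $g'(0)=\sum_j\langle\psi,H_j\psi\rangle\ge M/3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reach}]
Direct the edges of the grid from parent to child, and identify $[m]$ with $\F_2^L$. Add a source vertex for each $z\in\F_2^L$, with an edge to $(0,a)$ whenever $z\cdot a=1$. The graph is acyclic, with at most $n$ vertices and $O(n)$ edges. Source $z$ reaches a grid vertex with root $(0,a)$ exactly when $z\cdot a=1$.

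Fix the inputs of the grid problem and number the slots in order of time. Let slot $j$ ask about the vertex $v_j$, whose root is $(0,a_j)$. Write each operation as a unitary circuit with its own workspace, and hold the public coins in uniform superposition in a register used only as a control. Let $\psi$ be a purification of the initial state, including all workspaces. Let $W_j$ be the product of the updates that precede slot $j$.

Let $O_{j,z}$ be the operator that runs the query from $z$ to $v_j$, multiplies by $-1$ if the answer is positive, and runs the query backward. It is Hermitian and unitary. The guarantee of the data structure, for the sequence of updates followed by this single query, says that
\[
(-1)^{z\cdot a_j}\langle W_j\psi,\,O_{j,z}W_j\psi\rangle\ge1/3.
\]

To answer slot $j$, prepare the uniform superposition over $z$, apply $O_{j,z}$, apply the Hadamard transform to $z$, and measure it. This takes $O(t)$ probes. The correct outcome $a_j$ acts on the other registers as $\E_z(-1)^{z\cdot a_j}O_{j,z}$. Set
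\[
H_j=W_j^\dagger\left(\E_z(-1)^{z\cdot a_j}O_{j,z}\right)W_j .
\]
These operators satisfy the hypotheses of Lemma~\ref{lem:ordered}. Consider the process that makes all the updates and uses this procedure only for the slots in a set $J$. It answers all of $J$ correctly with probability $\|H_J\psi\|^2$.

By Lemma~\ref{lem:ordered}, for every choice of inputs this probability is at least $2^{-2M}$ for some $J$ with $|J|>M/200$. There are at most $2^M$ such sets. Hence one fixed $J$ has success probability at least $2^{-3M}$ on random inputs. Its process makes $O(Mt)$ probes, and Lemma~\ref{lem:grid} applies.
\end{proof}

\end{document}
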